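# Betti Langlands duality for Eisenstein series via factorization homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ho and Li showed that spectral Eisenstein series on a surface are the factorization homology of an $\mathsf E_2$-Hecke category. They predicted an automorphic counterpart, and a Langlands duality between the two $\mathsf E_2$-categories. We prove both predictions. For any reductive group $G$, any punctured curve $M$ and any ring of coefficients, the category generated by automorphic Borel Eisenstein series is the factorization homology over $M$ of the semi-infinite category of the affine Grassmannian. In characteristic zero, the latter is $\mathsf E_2$-equivalent to the Hecke category of the dual group, up to the sign familiar from geometric Satake. As a consequence, we obtain the Eisenstein part of the tamely ramified Betti Langlands equivalence in every genus:
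$$\mathsf{Eis}^{\mathsf{auto}}_{G,B}\simeq \mathsf{IndCoh}_{\mathsf{LS}_{\check B}(M)}\big(\mathsf{LS}_{\check G,\check B}(M,\partial M)\big).$$

## 1. Introduction

### 1.1. Motivation

Let $G$ be a connected complex reductive group with Borel subgroup $B=TN$ and dual group $\check G$. Let $X$ be a smooth connected projective curve, $S\subset X$ a non-empty finite set, and $M=X\setminus S$. Write $\mathsf{Bun}_{G,N}$ for the stack of $G$-bundles on $X$ with $N$-reductions along $S$. The Betti Langlands conjecture of Ben-Zvi and Nadler [BZN] predicts an equivalence
$$\mathsf{Shv}_{\mathcal N}(\mathsf{Bun}_{G,N})\simeq \mathsf{IndCoh}_{\mathcal N}\big(\mathsf{LS}_{\check G,\check B}(M,\partial M)\big).$$

Ho and Li [HL] proposed to approach this conjecture by assembling Eisenstein series from a disk, and they carried this out on the spectral side. They constructed an $\mathsf E_2$-category $\mathsf H_{\check G,\check B}=\mathsf{IndCoh}(\mathsf{LS}_{\check G,\check B}(D^2,S^1))$ and proved [HL, Theorems 1.3.4 and 1.3.7] that
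$$\int_M\mathsf H_{\check G,\check B}\simeq \mathsf{IndCoh}_{\mathsf{LS}_{\check B}(M)}\big(\mathsf{LS}_{\check G,\check B}(M,\partial M)\big).\tag{1.1.1}$$
The right side consists of the sheaves supported on $\check B$-local systems.

### 1.2. The goal of this paper

Two more steps are needed to turn (1.1.1) into a Langlands equivalence. Automorphic Eisenstein series must also be assembled from a disk, and the two categories on the disk must agree as $\mathsf E_2$-categories. These are Expectations 1.5.7 and 1.5.4 of [HL]. We prove both.

### 1.3. The main results

**1.3.1. Automorphic Eisenstein series.** Fix a commutative ring $k$ of coefficients, and consider
$$\mathsf{Bun}_{T,1}\xleftarrow{\ q\ }\mathsf{Bun}_{B,N}\xrightarrow{\ p\ }\mathsf{Bun}_{G,N},$$
where the subscript $1$ denotes a trivialization along $S$. Let $\mathsf{Eis}^{\mathsf{auto}}_{G,B}\subset\mathsf{Shv}(\mathsf{Bun}_{G,N})$ be generated under colimits by the objects $p_!q^*L$, with $L$ a locally constant complex.

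For $U\subset X$ open, let $\mathcal G(U)$ be the space of $G$-bundles trivialized away from an unspecified finite subset of $U$. It is stratified by semi-infinite orbits. Let $\mathsf H^{\mathsf{auto}}_{G,B}$ be the category of sheaves on $\mathcal G(\mathbb C)$ which are locally constant along the strata. Fusion makes it an $\mathsf E_2$-category (§3.1).

We frame $M$ by a holomorphic immersion $M\to\mathbb C$, which exists by [GN].

**Theorem 1.3.2** (§3.4). *For any commutative ring $k$,*
$$\int_M\mathsf H^{\mathsf{auto}}_{G,B}\simeq\mathsf{Eis}^{\mathsf{auto}}_{G,B}.$$

In particular, the right side depends only on the framed topological surface, and it satisfies $\otimes$-excision.

*Remark 1.3.3.* The theorem identifies $\mathsf H^{\mathsf{auto}}_{G,B}$ with the Eisenstein category of $(\mathbb P^1,\infty)$, which is $\mathsf{Shv}_{N(\!(z)\!)}(\mathsf{Gr}_G)$ by [HL, Example 1.5.9]. No construction of the fusion $\mathsf E_2$-structure is fixed in [HL]. We read the two Expectations with the construction of §3.1.

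**1.3.4. Langlands duality.** Now let $k$ be an algebraically closed field of characteristic $0$. The central element $(2\rho)(-1)\in\check G$ gives $\mathsf H_{\check G,\check B}$ a $\mathbb Z/2$-grading. Let $\mathsf H^\epsilon_{\check G,\check B}$ be the same category with the braiding of two odd objects multiplied by $-1$. This changes nothing when $G$ is semisimple and simply connected.

**Theorem 1.3.5** (§4.4). *There is an equivalence of $\mathsf E_2$-categories $\mathsf H^{\mathsf{auto}}_{G,B}\simeq\mathsf H^\epsilon_{\check G,\check B}$.*

**Theorem 1.3.6** (§4.5). *For every $G$ and every $(X,S)$ as above,*
$$\mathsf{Eis}^{\mathsf{auto}}_{G,B}\simeq\mathsf{IndCoh}_{\mathsf{LS}_{\check B}(M)}\big(\mathsf{LS}_{\check G,\check B}(M,\partial M)\big).$$
*This intertwines the automorphic and spectral Eisenstein functors, via an equivalence $\mathsf{Loc}(\mathsf{Bun}_{T,1})\simeq\mathsf{QCoh}(\mathsf{LS}_{\check T}(M))$.*

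**1.3.7. The method.** Both proofs use the category of exit paths in $\mathcal G(U)$. On a disk, its objects are coweights and its morphism spaces are open zastava spaces, that is, moduli spaces of monopoles.

For Theorem 1.3.2, we move Eisenstein series to very negative degrees by a Wakimoto functor at a puncture. There they corepresent stalks, so maps between them are chains on spaces of exit paths.

For Theorem 1.3.5, we build the linearized exit path category out of $\mathsf E_2$-cells. The cells are given by the Borel–Moore homology of centered monopole spaces. Poincaré duality then leaves one possible obstruction in each weight to mapping to the spectral side. This obstruction vanishes because complex conjugation acts on it by $-1$.

### 1.4. Relation to other work

Without monoidal structures, Theorem 1.3.5 follows from [ABG, Ras, Gai1]. From these works we use only the dimensions of certain Ext groups in [ABG]. The closest earlier result is the semi-infinite geometric Satake equivalence of [GLC3]. It is a factorizable, $T[\![z]\!]$-equivariant statement about $\mathsf D$-modules, used in the proof of the unramified geometric Langlands conjecture. Our argument does not use it.

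With punctures, Betti Langlands is known for the twice-punctured sphere by Dhillon–Taylor [DT], and in rank one for the thrice-punctured sphere by Nadler–Yun [NY]. Saffat [Saf] studies tamely ramified Eisenstein series on $\mathbb P^1$ at the level of functions. Færgeman–Kjærsgaard [FK] prove local constancy of the Betti automorphic category over the moduli of curves. Nocera–Porzio [NP] construct an $\mathsf E_2$-structure on the Ran Grassmannian with its Schubert stratification.

Several ideas are borrowed. Computing constant terms by contraction comes from [DG], and spaces of generic trivializations are studied in [Bar]. Categories whose morphisms are rational curves appear in [CJS]. Characterizing a factorization algebra by induction on weights follows [Gai2], and the cellular language follows [GKRW].

### 1.5. Questions and future work

We do not prove the full Betti Langlands conjecture, and we do not address compatibility with Hecke operators. Closed surfaces would require an $SO(2)$-equivariant form of Theorem 1.3.5. It would also be interesting to treat other parabolic subgroups, and to describe $\mathsf H^{\mathsf{auto}}_{G,B}$ spectrally over $\mathbb Z$.

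## 2. Preliminaries

### 2.1. Notation

Categories are $\infty$-categories, and $\mathsf{Vect}$ is the category of complexes of $k$-modules. In §2.4 and §4, $k$ is an algebraically closed field of characteristic $0$.

Let $B^-=TN^-$ be the opposite Borel subgroup and $\Lambda$ the cocharacter lattice. Let $\alpha_i$ be the simple roots and $a_i$ the simple coroots. The $a_i$ generate a monoid $\Lambda^+$, which orders $\Lambda$, and $|\beta|$ is the height of $\beta\in\Lambda^+$. Let $\nu$ be the sum of the positive coroots. A $T$-bundle $P$ has degree $\lambda$ if $\deg\chi(P)=\langle\chi,\lambda\rangle$ for all characters $\chi$.

$\mathsf{Shv}$ denotes all sheaves in the analytic topology. For a submersion $f$, the functor $f^*$ has a left adjoint $f_\sharp$, which commutes with base change. For smooth maps of complex spaces, $f_\sharp$ is a shift of $f_!$.

We use the *contraction principle* [KS, §3.7]. Suppose that the monoid $\mathbb A^1$ acts along the fibers of an affine map $\pi$ and contracts them onto a section $s$. If $F$ is locally constant along $\mathbb R_{>0}$-orbits, then $\pi_*F\simeq s^*F$ and $\pi_!F\simeq s^!F$.

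### 2.2. Exit paths

**2.2.1.** A *test space* is a locally compact Hausdorff space $\Sigma$ with a finite stratification which is locally triangulable. Varieties with algebraic stratifications are examples. A morphism is a continuous map sending each component of a stratum into a stratum.

Let $\mathsf{Cons}(\Sigma)$ be the category of sheaves which are locally constant on strata, with values in $\mathcal V=\mathsf{Vect}$ or in spaces. By exodromy [HPT], $\mathsf{Cons}(\Sigma)\simeq\mathsf{Fun}(\Pi(\Sigma),\mathcal V)$. The exit path category $\Pi(\Sigma)$ is functorial and compatible with products.

For a presheaf $\mathcal Y$ on test spaces, put
$$\Pi(\mathcal Y)=\operatorname*{colim}_{\Sigma\to\mathcal Y}\Pi(\Sigma),\qquad \mathsf{Shv}(\mathcal Y)=\lim_{\Sigma\to\mathcal Y}\mathsf{Shv}(\Sigma),$$
using $*$-pullbacks. Then $\mathsf{Cons}(\mathcal Y):=\lim\mathsf{Cons}(\Sigma)$ equals $\mathsf{Fun}(\Pi(\mathcal Y),\mathcal V)$. We write $h_x$ for the object corepresenting the stalk at $x$.

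**Lemma 2.2.2.**

(a) *$\Pi$ preserves colimits and finite products.*

(b) *A map of presheaves which is an equivalence on germs induces an equivalence on $\Pi$.*

(c) *Stratify $[0,1]$ by $\{0\}$ and $(0,1]$. Suppose $\mathcal Y\times[0,1]\to\mathcal Y$ fixes $\mathcal Y_0\subset\mathcal Y$, is the identity at time $1$, and lands in $\mathcal Y_0$ at time $0$. Then $\Gamma(\mathcal Y,F)\simeq\Gamma(\mathcal Y_0,F)$ for $F\in\mathsf{Cons}(\mathcal Y)$.*

*Proof.* Part (a) is formal. For (b), $\mathsf{Cons}$ satisfies hyperdescent for open covers, so the functor on $\Pi$ is fully faithful. It is essentially surjective because objects come from points. In (c), the interval has $\Pi=\Delta^1$. Hence $\Pi(\mathcal Y_0)\to\Pi(\mathcal Y)$ is a left adjoint, and restriction along it does not change limits. ∎

Likewise, a homotopy over the unstratified interval gives an isomorphism of functors on $\Pi$.

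### 2.3. Zastava spaces

**2.3.1.** We recall the following from [BFGM]. For $\beta=\sum n_ia_i$, put $U^\beta=\prod\mathsf{Sym}^{n_i}U$. The open zastava space $\mathring Z^\beta(U)$ classifies $G$-bundles on $X$ with a reduction to $N$ and a $B^-$-reduction of degree $\beta$, transversal outside a finite subset of $U$. It is smooth of dimension $2|\beta|$. The failure of transversality defines a map to $U^\beta$.

It has a partial compactification $j:\mathring Z^\beta(U)\hookrightarrow Z^\beta(U)$. A point of $Z^\beta(U)$ is a divisor $D\in U^\beta$ together with a point of some $\mathring Z^\gamma(U)$ whose divisor is at most $D$. The map $\pi:Z^\beta(U)\to U^\beta$ is affine, and $\nu$ contracts it onto a section $s$. These spaces factorize over disjoint unions. They can be twisted by a $T$-bundle, and the twist depends only on that bundle near $D$.

Write $\mathring Z^\beta=\mathring Z^\beta(\mathbb C)$. For example, $\mathring Z^{a_i}=\mathbb C\times\mathbb C^\times$, and $T$ acts on the second factor through $\alpha_i$. Let $\sigma$ be complex conjugation for the split form of $G$.

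**Lemma 2.3.2.** *With $a$ running over the positive coroots,*
$$\sum_{\beta,\,i}(-1)^i\operatorname{tr}\big(\sigma\mid H_i(\mathring Z^\beta,\mathbb Q)\big)\,e^\beta=\prod_{a>0}\frac{1-(-1)^{|a|}e^a}{1+(-1)^{|a|}e^a}.$$

*Proof.* By the Gindikin–Karpelevich formula (see [BFK]), the $\mathbb F_q$-points with divisor supported at $0$ have generating series $\prod_a(1-q^{|a|-1}e^a)/(1-q^{|a|}e^a)$. The Euler product over $\mathbb A^1$ gives
$$\sum_\beta\#\mathring Z^\beta(\mathbb F_q)\,e^\beta=\prod_a\frac{1-q^{|a|}e^a}{1-q^{|a|+1}e^a}.$$
By Chebotarev's theorem, the virtual Galois character of $H^*_c(\mathring Z^\beta)$ is obtained by replacing $q$ with the inverse cyclotomic character. At complex conjugation, this means $q=-1$. Poincaré duality introduces no sign because the complex dimension is even. ∎

### 2.4. The spectral Hecke category

**2.4.1.** Put $V=\check{\mathfrak g}/\check{\mathfrak b}$. The stack $\mathsf{LS}_{\check G,\check B}(D^2,S^1)\simeq V[-1]/\check B$ is the relative loop space of $B\check B\to B\check G$ [HL, §3.4]. Pushforward along its zero section is an $\mathsf E_2$-functor $\mathsf{Rep}(\check B)\to\mathsf H_{\check G,\check B}$, induced by the map of pairs $(B\check B,B\check B)\to(B\check B,B\check G)$.

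Let $\mathcal O(\lambda)$ be the image of the character $-\lambda$. These objects are compact generators. By linear Koszul duality, compatibly with composition,
$$\mathsf{Hom}(\mathcal O(\lambda+\beta),\mathcal O(\lambda))=\mathfrak A_\beta,\qquad \mathfrak A=C^*\big(\check{\mathfrak n},\mathsf{Sym}(V[-2])\big).$$
Here $\mathfrak A_\beta$ is the part of weight $-\beta$, so that
$$H^d(\mathfrak A_\beta)=\bigoplus_{b+2m=d}H^b(\check{\mathfrak n},\mathsf{Sym}^mV)_{-\beta}.$$

The spaces $H^1(\check{\mathfrak n})$ and $V^{\check{\mathfrak n}}$ have only the weights $-a_i$. So if $|\beta|\ge2$, the complex $\mathfrak A_\beta$ has cohomology in degrees $\ge2$, and only $m=0$ contributes to degree $2$.

The construction of [HL] is functorial for reflections of the disk. A reflection inverts loops, so it acts on the $m$-th graded piece by $(-1)^m$.

**Proposition 2.4.2** ([ABG]). *We have $\dim H_{2|\beta|-d}(\mathring Z^\beta)=\dim H^d(\mathfrak A_\beta)$.*

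*Proof.* Both sides depend only on the root system. Let $\mathbf I\subset G[\![z]\!]$ and $\mathbf I^-\subset G[z^{-1}]$ be the preimages of $B$ and $B^-$. Choose regular dominant $\mu$ and $\lambda=\mu+\beta$.

The equivalence of [ABG, §§8–9] sends Wakimoto sheaves to line bundles on $T^*(\check G/\check B)$. For $\lambda$ and $\mu$, the Wakimoto sheaves are the costandard sheaves of $\mathbf Iz^\lambda,\mathbf Iz^\mu\subset\mathsf{Gr}_G$. Hence $\operatorname{Ext}^d(\nabla_\lambda,\nabla_\mu)\simeq H^d(\mathfrak A_\beta)$. By Verdier duality and contraction in the slice $\mathbf I^-z^\mu$, the same group is
$$H_c^{d+2|\beta|}(\mathbf Iz^\lambda\cap\mathbf I^-z^\mu).$$

The orbit $\mathbf Iz^\lambda=N[\![z]\!]z^\lambda$ is the moduli space of $B$-bundles on $\mathbb P^1$ of degree $-\lambda$, trivialized at $\infty$. Such a point lies in $\mathbf I^-z^\mu$ exactly when the $G$-bundle has a $B^-$-reduction of degree $-\mu$ which is standard at $\infty$. That reduction is unique, being the Harder–Narasimhan reduction. So the intersection is $\mathring Z^\beta$, and Poincaré duality finishes the proof. ∎

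## 3. Automorphic Hecke categories and Eisenstein series

We construct $\mathsf H^{\mathsf{auto}}_{G,B}$ in §3.1. We relate Eisenstein series to stalks in §3.2 and §3.3, and prove Theorem 1.3.2 in §3.4.

### 3.1. The functor $\mathcal E$

**3.1.1.** For $U\subset M$ open, let $\mathcal G(U)=\prod'_{x\in U}\mathsf{Gr}_{G,x}$ be the set of $G$-bundles on $X$ trivialized outside a finite subset of $U$. For $y\in\mathcal G(U)$, the constant $B^-$-reduction extends to $X$, and we call its degree the *degree* of $y$. On a single Grassmannian, the locus of degree $\lambda$ is $N^-(\!(z)\!)z^{-\lambda}$. The degree can only drop under specialization.

We make $\mathcal G(U)$ a presheaf. A $\Sigma$-point is a map $\Sigma\to\mathcal G(U)$ with two properties:

- It locally lifts to a continuous map into a finite type piece of the Beilinson–Drinfeld Grassmannian over some $\mathsf{Sym}^dU$.
- Its degree is locally constant along each stratum.

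Other spaces of rational data below are made into presheaves in the same way, by locally factoring through algebraic families.

Let $\mathcal G(U)_J$ be the locus with degree in $J\subset\Lambda$. Let $\mathcal G_T(U)$ and $\mathcal G_N(U)$ be the loci coming from $T$ and $N$. Forgetting $D$ gives a map $Z^\beta(U)\to\mathcal G_N(U)$, which identifies $\mathring Z^\beta(U)$ with $\mathcal G_N(U)_\beta$. All of this depends only on the Riemann surface $U$. We define
$$\mathcal E(U)=\Pi(\mathcal G(U)),\qquad \mathsf H^{\mathsf{auto}}_{G,B}=\mathsf{Cons}(\mathcal G(\mathbb C))=\mathsf{Fun}(\mathcal E(\mathbb C),\mathsf{Vect}).$$

**Proposition 3.1.2.** *$\mathcal E$ is a locally constant factorization algebra. Hence $\mathsf H^{\mathsf{auto}}_{G,B}$ is an $\mathsf E_2$-category, and $\int_M\mathsf H^{\mathsf{auto}}_{G,B}\simeq\mathsf{Cons}(\mathcal G(M))$.*

*Proof.* We have $\mathcal G(U\sqcup U')=\mathcal G(U)\times\mathcal G(U')$. Indeed, by semicontinuity, a sum of two degrees is locally constant only if each summand is. So $\mathcal E$ is multiplicative.

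For a germ of a $\Sigma$-point, let $F$ be the finite set of limit points of the supports of the modifications. The germ lies in $\mathcal G(U)$ exactly when $F\subset U$. The finite disjoint unions of disks containing $F$ form a cofiltered poset. By Lemma 2.2.2, $\mathcal E(M)=\operatorname{colim}\mathcal E(U)$, over all finite disjoint unions of disks $U\subset M$. The same holds for open subsets of $M$.

Dilations show that $\mathcal E$ inverts inclusions of concentric round disks. Passing to the union, the same holds for the inclusion of a round disk in $\mathbb C$. Given arbitrary disks $D\subset D'$, uniformize both around a common point. Choose $D_1\subset D_2\subset D$ with $D_1$ round in $D$ and $D_2$ round in $D'$. Then $\mathcal E(D)\simeq\mathcal E(D')$ by two-out-of-six.

Thus $\mathcal E(\mathbb C)$ is an $\mathsf E_2$-algebra [Lur, 5.4.5.9]. On opens where the immersion $M\to\mathbb C$ is injective, $\mathcal E$ is canonically pulled back from $\mathbb C$. Locally constant factorization algebras form a sheaf [Mat], so $\mathcal E(M)\simeq\int_M\mathcal E(\mathbb C)$. Finally, $\mathsf{Fun}(-,\mathsf{Vect})$, with left Kan extensions, is symmetric monoidal and preserves colimits. ∎

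**Lemma 3.1.3.** *The map $\mathcal G_T(M)\to\mathsf{Bun}_{T,1}$ induces an equivalence on $\Pi$.*

*Proof.* We may take $T=\mathbb G_m$. On germs, $\mathcal G_T(M)$ is the group completion of the commutative monoid $\bigsqcup_d\mathsf{Sym}^dM$. This monoid is cancellative, so this is also its homotopy group completion, which $\Pi$ preserves. For $d\gg0$, the Abel–Jacobi map $\mathsf{Sym}^dM\to\mathsf{Bun}^d_{T,1}$ is an affine space bundle. ∎

### 3.2. Eisenstein series of very negative degree

**3.2.1.** Let $g$ be the genus of $X$. Call $\lambda$ *deep* if $\langle\alpha,\lambda\rangle\le-2g-|S|$ for all positive roots $\alpha$. A $T$-bundle $P$ of deep degree has $H^0(\mathfrak n_P)=0$ and $H^1(\mathfrak n^-_P(-S))=0$. In deep degree, therefore:

1. $p$ is smooth.
2. $q$ is an iterated affine space bundle, which $\nu$ contracts onto a section.
3. $\mathsf{Bun}_{T,1}\to\mathsf{Bun}_{B^-,1}$ is a torsor under a unipotent group scheme.

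Let $\iota:\mathsf{Bun}_{T,1}\to\mathsf{Bun}_{G,N}$ be the natural map. For $x\in\mathsf{Bun}^\lambda_{T,1}$ with $\lambda$ deep, let $O_x$ be the universal cover of $\mathsf{Bun}^\lambda_{T,1}$ based at $x$. It is contractible, because $\mathsf{Bun}^\lambda_{T,1}$ is a torsor under a semi-abelian variety. Put
$$Y_x=\mathsf{Bun}_{B,N}\times_{\mathsf{Bun}_{T,1}}O_x,\qquad E_x=(Y_x\to\mathsf{Bun}_{G,N})_\sharp\,k.$$
Up to shift, $E_x$ is the Eisenstein series of the universal local system. The base point gives a tautological element of its stalk at $\iota(x)$.

**Lemma 3.2.2.** *Let $F\in\mathsf{Eis}^{\mathsf{auto}}_{G,B}$.*

(a) *For $\mu$ deep, the pullback of $F$ to $\mathsf{Bun}^\mu_{B^-,1}$ is locally constant.*

(b) *The tautological element induces $\mathsf{Hom}(E_x,F)\simeq F_{\iota(x)}$.*

*Proof.* (a) We may take $F=p_!q^*L$, with $L$ supported in one degree $\lambda$. The fiber product
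$$Z=\mathsf{Bun}^\mu_{B^-,1}\times_{\mathsf{Bun}_{G,N}}\mathsf{Bun}^\lambda_{B,N}$$
classifies pairs of reductions which are transversal along $S$. So it is the family of twisted forms of $\mathring Z^{\mu-\lambda}(M)$ over $\mathsf{Bun}^\mu_{T,1}$.

For a polydisk $O$ in the base, the universal $T$-bundle on $O\times M$ is holomorphically trivial, since $O\times M$ is Stein and $H^2(O\times M,\mathbb Z)=0$. Hence $Z\to\mathsf{Bun}^\mu_{T,1}$ is a locally trivial fibration. By (3), replacing $\mathsf{Bun}_{B^-,1}$ by $\mathsf{Bun}_{T,1}$ in the fiber product gives an affine space bundle over $Z$. By base change, $\iota^*F$ is locally constant in degree $\mu$. The claim follows from (3).

(b) The torus $T^S$ acts on level structures, and $p$ and $q$ are equivariant. So $F$ is *monodromic*, meaning locally constant along $T^S$-orbits. The map $p$ carries orbits of the contracting action in (2) into $T^S$-orbits. By contraction and (a),
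$$\mathsf{Hom}(E_x,F)=\Gamma(Y_x,F)=\Gamma(O_x,F)=F_{\iota(x)}.\qquad∎$$

**3.2.3. The Wakimoto functor.** Fix a point of $S$ with local coordinate $z$. Let $\mathbf I_0\subset G[\![z]\!]$ be the preimage of $N$. Write $\mathsf{Bun}_{G,N}=\mathcal B/\mathbf I_0$, where $\mathcal B$ has full level structure at this point. Put $\mathsf{Hk}=\mathcal B/(\mathbf I_0\cap z^\nu\mathbf I_0z^{-\nu})$. The maps $r_0(b)=b$ and $r_1(b)=bz^\nu$ from $\mathsf{Hk}$ to $\mathsf{Bun}_{G,N}$ are affine space bundles. Set $W=r_{1\sharp}r_0^*$.

On monodromic sheaves, $W$ is a shift of convolution with a universal monodromic standard sheaf, and is therefore an equivalence [Tay, EE]. We recall the reason. A reduced expression reduces the claim to a simple reflection. There the kernel is the $!$-extension of an invertible local system of $k[\Lambda]$-modules from the complement of the diagonal in $\mathbb P^1\times\mathbb P^1$, and the $*$-extension gives the inverse.

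The fiber of $r_0$ is $N[\![z]\!]/z^\nu N[\![z]\!]z^{-\nu}$, so these modifications preserve $B$-reductions. In fact, $r_1$ induces
$$\mathsf{Bun}^\lambda_{B,N}\times_{\mathsf{Bun}_{G,N},\,r_0}\mathsf{Hk}\simeq\mathsf{Bun}^{\lambda-\nu}_{B,N}.\tag{3.2.4}$$
By base change, $W$ sends $p_!q^*L$ to a shift of the Eisenstein series of a translate of $L$. So $W$ is an autoequivalence of $\mathsf{Eis}^{\mathsf{auto}}_{G,B}$ which lowers degrees by $\nu$.

### 3.3. Eisenstein series corepresent stalks

A point $y\in\mathcal G(M)$ is trivialized near $S$, so it gives a point $b(y)\in\mathcal B$. Define $u_n:\mathcal G(M)\to\mathsf{Bun}_{G,N}$ by $u_n(y)=b(y)z^{n\nu}$. For $x\in\mathcal G_T(M)$, let $x_n$ be the corresponding point of $\mathsf{Bun}_{T,1}$.

**Proposition 3.3.1.** *Let $J\subset\Lambda$ be finite, with $J-n\nu$ deep. Let $x\in\mathcal G_T(M)$ have degree $\lambda\in J$. Then $u_n^*E_{x_n}$, with its tautological element, corepresents the stalk at $x$ in $\mathsf{Cons}(\mathcal G(M)_J)$. The same holds for sheaves of spaces.*

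*Proof.* On the locus of degree $\mu$, the map $u_n$ factors through $\mathsf{Bun}^{\mu-n\nu}_{B^-,1}$. So the sheaf is constructible by Lemma 3.2.2(a), whose proof also applies to sheaves of spaces. By base change and adjunction,
$$\mathsf{Hom}(u_n^*E_{x_n},F)=\Gamma(\mathcal Y,F),\qquad \mathcal Y=\mathcal G(M)_J\times_{\mathsf{Bun}_{G,N}}Y_{x_n}.$$

We describe $\mathcal Y$. Let $P$ be the $T$-bundle obtained from the trivial one by the modification $z^{n\nu}$. Let $\mathcal N$ be the group of rational sections of $N^-_P$ which are regular and equal to $1$ along $S$. It acts on $\mathcal G(M)$ by changing the trivialization, and this preserves both the degree and $u_n$. Let $\mathcal G^\lambda\subset\mathcal G(M)$ be the locus where the constant $B$-reduction extends to one of degree $\lambda$.

A $B$-reduction of $u_n(y)$ compatible with the level structure is a rational section of $(G/B)_P$ passing through the base point along $S$. It lies generically in the big cell, so it equals $mB$ for a unique $m\in\mathcal N$. This works in algebraic families, because the poles of $m$ form a closed set disjoint from $S$, hence finite over the base. Writing $y=my'$, we obtain
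$$\mathcal Y\simeq\mathcal N\times\big(\mathcal G^\lambda_J\times_{\mathsf{Bun}_{T,1}}O_{x_n}\big).\tag{3.3.2}$$

Conjugation by $\nu(t)^{-1}$, for $t\in[0,1]$, contracts $\mathcal N$ without changing degrees. Next, the action of $\nu(t)$ on $\mathcal G^\lambda_J$ extends to $t=0$, where it replaces a $B$-bundle by the induced $T$-bundle. It preserves the degree for $t>0$, and at $t=0$ it lands in $\mathcal G_T(M)_\lambda$. By Lemma 2.2.2(c),
$$\Gamma(\mathcal Y,F)=\Gamma\big(\mathcal G_T(M)_\lambda\times_{\mathsf{Bun}_{T,1}}O_{x_n},F\big).$$
The last presheaf has contractible $\Pi$ by Lemma 3.1.3. Hence $\Gamma(\mathcal Y,F)=F_x$. ∎

So $h_x$ is compatible with restriction between finite sets $J$ containing $\deg x$. It follows that $\Pi(\mathcal G(M)_J)$ is a full subcategory of $\mathcal E(M)$. Contracting by $\nu^{-1}$ shows that every object of $\mathcal E(M)$ is isomorphic to a point of $\mathcal G_T(M)$.

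**Corollary 3.3.3.** *For $J$ finite and $F\in\mathsf{Cons}(\mathcal G(\mathbb C)_J)$,*
$$\mathsf{Hom}(h_0|_J,F)\simeq\Gamma(\mathcal G_N(\mathbb C)_J,F).$$
*The space of objects of $\mathcal E(\mathbb C)$ is $\Lambda$, and the paths $t\mapsto\nu(t)y$ give $\mathring Z^\beta\simeq\mathsf{Map}(0,\beta)$.*

*Proof.* Take $(X,S)=(\mathbb P^1,\infty)$, so that $O_{x_n}$ is a point. A divisor of degree zero on $\mathbb C$ is the divisor of a unique rational function $f$ with $f(\infty)=1$. Acting by such $f$ gives $\mathcal G^0\simeq\mathcal G_T(\mathbb C)_0\times\mathcal G_N(\mathbb C)$. The first claim now follows from (3.3.2), since the other two factors are contractible. For the mapping spaces, take $J=\{\beta\}$ and let $F$ be a constant sheaf of spaces. ∎

### 3.4. Proof of Theorem 1.3.2

The pair $(u_n,u_{n+1})$ lifts canonically to $\mathsf{Hk}$. The unit $r_0^*F\to r_1^*WF$ therefore gives a map $u_n^*F\to u_{n+1}^*WF$. Define
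$$\Phi(F)=\operatorname*{colim}_n\,u_n^*W^nF.$$
By Lemma 3.2.2(a), this is a continuous functor $\mathsf{Eis}^{\mathsf{auto}}_{G,B}\to\mathsf{Cons}(\mathcal G(M))$.

Let $x\in\mathcal G_T(M)$. By (3.2.4), $WE_{x_n}\simeq E_{x_{n+1}}$ for $n\gg0$, and the transition maps preserve tautological elements. Put $E(x)=W^{-n}E_{x_n}$. These objects generate $\mathsf{Eis}^{\mathsf{auto}}_{G,B}$.

On each $\mathcal G(M)_J$ with $J$ finite, the sequence defining $\Phi(E(x))$ is eventually constant with value $h_x$, by Proposition 3.3.1. So $\Phi(E(x))\simeq h_x$. By Lemma 3.2.2(b) and the invertibility of $W$, the map
$$\mathsf{Hom}(E(x),F)\to\mathsf{Hom}(h_x,\Phi(F))=\Phi(F)_x$$
is an isomorphism for every $F$. Hence $\Phi$ is fully faithful. Its image contains the generators $h_x$, so it is an equivalence. Proposition 3.1.2 completes the proof. ∎

*Remark 3.4.1.* The proof of Lemma 3.2.2(b) shows that $\iota^*$ is right adjoint to $p_\sharp q^*$ in deep degrees. So, up to a shift in each degree, $\Phi\circ p_!q^*$ is left Kan extension along $\Pi(\mathcal G_T(M))\to\mathcal E(M)$.

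## 4. Langlands duality for Hecke categories

We set up the cellular method in §4.1 and compute the automorphic cells in §4.2. We compare the two sides weight by weight in §4.3 and §4.4.

### 4.1. Positive $\mathsf E_2$-categories

**4.1.1.** We work with $\mathsf{Vect}$-enriched categories with a specified space of objects, the categorical algebras of [GH]. An $\mathsf E_2$-algebra $\mathcal C$ among these is *positive* if:

- its $\mathsf E_2$-space of objects is $\Lambda$;
- $\mathsf{End}(\lambda)=k$;
- $\mathsf{Hom}(\lambda,\mu)=0$ unless $\lambda\le\mu$.

Let $\mathsf{Pos}$ be the category of these, with functors which are the identity on $\Lambda$. For $\beta>0$, put $A_\beta(\mathcal C)=\mathsf{Hom}(0,\beta)$. By translation, this is also $\mathsf{Hom}(\lambda,\lambda+\beta)$.

All operations are additive in the weight $\mu-\lambda$. So the category $\underline\Lambda$ with only scalar morphisms is a zero object, and $\mathsf{Pos}$ is closed under colimits among $\mathsf E_2$-algebras under $\underline\Lambda$. The functor $A=(A_\beta)$ is conservative and preserves limits and sifted colimits. In particular, every object is a sifted colimit of free ones.

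Let $\mathcal T$ be the degree zero component of $\int_{S^1\times\mathbb R}\Lambda$. It is a $K(\Lambda,1)$. Surrounding a disk by an annulus makes $\mathcal T$ act on every positive category, fixing the objects. So each $A_\beta$ is a module over $R=C_*(\mathcal T)$. Let $\mathsf{Free}$ be the left adjoint from graded $R$-modules to $\mathsf{Pos}$.

**4.1.2. Indecomposables.** For a category $\mathcal D$ over $\underline\Lambda$, put $\mathsf{Bar}(\mathcal D)=\underline\Lambda\otimes_{\mathcal D}\underline\Lambda$. This is a $\Lambda\times\Lambda$-graded complex. If $k_\lambda$ is the pullback of the simple functor at $\lambda$, then
$$\mathsf{Hom}(\mathsf{Bar}(\mathcal D)_{\lambda,\mu},E)=\mathsf{Hom}_{\mathsf{Fun}(\mathcal D,\mathsf{Vect})}(k_\lambda,k_\mu\otimes E).$$
So $\mathsf{Bar}$ preserves colimits. It is also symmetric monoidal.

For $\mathcal C\in\mathsf{Pos}$, the complexes $K_\beta=\mathsf{Bar}(\mathcal C)_{0,\beta}$ thus form a $\Lambda^+$-graded $\mathsf E_2$-algebra $K(\mathcal C)$. The normalized bar complex gives a map $A_\beta\to K_\beta[-1]$.

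A *labeled union of disks* $\mathbf U$ is a finite disjoint union of disks $U_j\subset\mathbb C$, with labels $\beta_j>0$ of sum $\beta$. We identify it with the open set $\prod U_j^{\beta_j}\subset\mathbb C^\beta$. The assignment $K(\mathbf U)=\bigotimes K(U_j)_{\beta_j}$ is functorial for inclusions. Those $\mathbf U$ with at least two disks form a basis of $\mathbb C^\beta\setminus\Delta$, where $\Delta$ is the main diagonal. Taking the colimit over these, define
$$Q_\beta(\mathcal C)=\operatorname{cofib}\big(\operatorname{colim}K(\mathbf U)\to K_\beta\big)[-1].$$

**Lemma 4.1.3.**

(a) *Suppose $f:\mathcal C\to\mathcal C'$ is an isomorphism on $A_\gamma$ for all $\gamma<\beta$. Then $A_\beta\to K_\beta[-1]\to Q_\beta$ induce isomorphisms on the cofibers of $f$.*

(b) *$Q$ preserves colimits, and $F\to Q(\mathsf{Free}\,F)$ is an isomorphism for every graded $R$-module $F$.*

*Proof.* For (a), all other terms of the bar complex and of the colimit involve only lower weights.

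For (b), $Q$ preserves sifted colimits by construction. Let $F=R\otimes E$. Then $\mathsf{Free}\,F$ is obtained from $\underline\Lambda$ by freely adjoining complexes $E_\beta$ of morphisms $0\to\beta$. Since $\mathsf{Bar}$ is symmetric monoidal and preserves colimits, $\mathsf{Bar}(\mathsf{Free}\,F)$ is the $\mathsf E_2$-coproduct of the group algebra $k[\Lambda]$ with the free $\mathsf E_2$-algebra on $E[1]$. This coproduct is
$$\bigoplus_nC_*(\mathcal U_n)\otimes_{\mathfrak S_n}E[1]^{\otimes n},$$
where $\mathcal U_n\to\mathsf{Conf}_n(\mathbb C)$ has fiber $\int_{\mathbb C\setminus c}\Lambda$ over $c$.

Passing to $K$ selects the degree zero component of this fiber, which is a $K(H_1(\mathbb C\setminus c,\Lambda),1)$. Small annuli around the points identify it with $\mathcal T^n$. So $K(\mathsf{Free}\,F)$ is the free $\mathsf E_2$-algebra on $F[1]$.

For a free $\mathsf E_2$-algebra, $K(\mathbf U)$ is the homology of the labeled configurations lying over $\mathbf U$. The colimit is therefore the summand with at least two points, and $Q(\mathsf{Free}\,F)=F$. The general statements follow by taking sifted colimits of free objects. ∎

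**4.1.4. The two examples.** Let $\mathcal C^a$ be the linearization of $\mathcal E(\mathbb C)$.

Let $\ell$ be the odd line placed in cohomological degree $1$. It is an invertible complex of super vector spaces with trivial symmetry. Let $\mathcal C^s$ be the opposite of the category spanned by the objects $\mathcal O(\lambda)\otimes\ell^{\langle2\rho,\lambda\rangle}$ in $\mathsf H_{\check G,\check B}\otimes\mathsf{sVect}$.

Both categories are positive, with
$$A^a_\beta=C_*(\mathring Z^\beta),\qquad A^s_\beta=\mathfrak A_\beta[2|\beta|].$$
Applying $\mathsf{Fun}(-,\mathsf{Vect})$ to them gives $\mathsf H^{\mathsf{auto}}_{G,B}$ and $\mathsf H^\epsilon_{\check G,\check B}$.

Reflection of $\mathbb C$ defines an autoequivalence $\mathcal C\mapsto\overline{\mathcal C}$ of $\mathsf{Pos}$. Let $\mathsf{Pos}^\sigma$ be the category of objects with an equivalence $\sigma:\mathcal C\simeq\overline{\mathcal C}$. The constructions above are compatible with this structure.

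On $\mathcal C^a$, we take $\sigma$ to be complex conjugation. On $\mathcal C^s$, we take the reflection of §2.4.1, composed with multiplication by $(-1)^{|\beta|}$ in weight $\beta$. The generators of $\mathfrak A$ of weight $-a$ in $\check{\mathfrak n}^*$ and $V$ then have signs $(-1)^{|a|}$ and $-(-1)^{|a|}$. By Lemma 2.3.2,
$$\sum_i(-1)^i\operatorname{tr}(\sigma\mid H_iA^a_\beta)=\sum_i(-1)^i\operatorname{tr}(\sigma\mid H_iA^s_\beta).\tag{4.1.5}$$

### 4.2. The automorphic cells

Let $\mathbb C^\beta_0$ and $\mathring Z^\beta_0$ be the loci where the divisor has center of mass $0$. Then $\mathring Z^\beta=\mathbb C\times\mathring Z^\beta_0$.

**Proposition 4.2.1.** *There is a $\sigma$-equivariant isomorphism $(Q_\beta(\mathcal C^a)[1])^*\simeq C^*_c(\mathring Z_0^\beta)$. Hence*
$$H_iQ_\beta(\mathcal C^a)\simeq H^{4|\beta|-3-i}(\mathring Z^\beta),$$
*by an isomorphism which anticommutes with $\sigma$.*

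*Proof.* Consider $\mathcal K=s^!j_!k\simeq\pi_!j_!k$ on $\mathbb C^\beta$. The simple functor $k_\lambda$ is the extension by zero of the constant sheaf on the locus of degree $\lambda$. Under $Z^\beta\to\mathcal G$, the sheaves $k_0$ and $k_\beta$ pull back to $s_*k$ and $j_!k$. Pullback therefore gives maps
$$K(\mathbf U)^*\to\Gamma(\mathbf U,\mathcal K),\tag{4.2.2}$$
natural in $\mathbf U$ and compatible with products.

We claim that they are isomorphisms. By Künneth, uniformization and dilation, it suffices to treat the single disk $\mathbb C$. Only degrees between $0$ and $\beta$ contribute, so we restrict to these. Put $J=\{\gamma:0<\gamma\le\beta\}$.

The fiber of $h_0\to k_0$ is the extension by zero of $h_0|_J$, and $\mathsf{Hom}(h_0,k_\beta)=0$. Similarly, $\Gamma(Z^\beta,j_!k)=0$ by contraction. By Corollary 3.3.3, the map (4.2.2) is thus a shift of the pullback
$$\Gamma(\mathcal G_N(\mathbb C)_J,k_\beta)\to\Gamma(Z^\beta\setminus s(\mathbb C^\beta),j_!k).$$

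The presheaf $\mathcal G_N(\mathbb C)_J$ is covered by algebraic families, whose fiber products are again algebraic families. By descent, we may base change to such a family $Y$. The zastava space then becomes the variety $Y'$ of pairs $(y,D)\in Y\times\mathbb C^\beta$ such that $D$ dominates the divisor of $y$.

The projection $f:Y'\to Y$ is an isomorphism over the open locus $Y_\beta$ of degree $\beta$. On the closure of $f^{-1}(Y_\beta)$, the divisor $D$ is supported on the poles of the family, so $f$ is finite there. Since $f^*k_\beta$ is supported on this closure, $f_*f^*k_\beta=k_\beta$. This proves the claim.

Taking the limit over the basis of $\mathbb C^\beta\setminus\Delta$, we get
$$(Q_\beta[1])^*\simeq\Gamma_\Delta(\mathbb C^\beta,\mathcal K)\simeq\Gamma_{\{0\}}(\mathbb C^\beta_0,\mathcal K)\simeq\Gamma_c(\mathbb C_0^\beta,\mathcal K)=C_c^*(\mathring Z^\beta_0).$$
The second step uses translation invariance, and the third uses contraction by dilations.

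Finally, $\mathring Z_0^\beta$ is smooth of odd complex dimension $2|\beta|-1$, so $\sigma$ reverses its orientation. Poincaré duality gives the last statement. ∎

### 4.3. Generators

We first match the two sides in height one. We then show that the spectral side needs no further generators.

**Lemma 4.3.1.** *There is a $\sigma$-equivariant isomorphism of $R$-modules $A^a_{a_i}\simeq A^s_{a_i}$.*

*Proof.* Both have homology $k$ in degrees $0$ and $1$, and $\sigma=1$ on $H_0$. Such a module is classified by a class in $\operatorname{Ext}^2_R(k,k)=\operatorname{Hom}(\Lambda,k)$. This class records the operators $\partial_\lambda:H_0\to H_1$ for $\lambda\in H_1(\mathcal T)=\Lambda$.

We show that the class is a nonzero multiple of $\alpha_i$ on both sides. This suffices: since $\operatorname{Ext}^1_R(k,k)=0$, maps between the two modules are then determined up to homotopy by their effect on $H_0$. So any isomorphism commutes with $\sigma$.

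*The automorphic side.* The loop $\lambda$ adds the divisor $\lambda\cdot(w-w_0)$, where $w$ travels around a large circle. In the product decomposition from Corollary 3.3.3, it acts on $\mathring Z^{a_i}=\mathbb C\times\mathbb C^\times$ through the corresponding rational function. Over $x\in\mathbb C$, it multiplies the second coordinate by
$$\big((x-w)/(x-w_0)\big)^{\pm\langle\alpha_i,\lambda\rangle}.$$
The winding number is $\pm\langle\alpha_i,\lambda\rangle$.

*The spectral side.* The annulus acts through $\int_{S^1}\mathsf{Rep}(\check B)=\mathsf{QCoh}(\check B/\check B)$ [HL, §3.3]. So the loop $\lambda$ acts as multiplication by the function $m_\lambda$, the value of the character $\mp\lambda$ on the boundary monodromy. For a morphism $y:c\to c'$ between our generators, $m_\lambda-1$ acts on the cone, up to sign, by
$$\mathsf{Cone}(y)\to c[1]\xrightarrow{\ \partial_\lambda y\ }c'\to\mathsf{Cone}(y).$$

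Let $\check P_i$ be the minimal parabolic subgroup. The structure sheaf of $\mathsf{LS}_{\check P_i,\check B}(D^2,S^1)$ has two cohomology sheaves. Up to twist and shift, it is the cone of an element $y\in H_0A^s_{a_i}$.

This stack is the loop space of $\check P_i/\check B=\mathbb P^1$ modulo $\check P_i$. Its ring of functions is $H^0(\mathcal O)\oplus H^1(\Omega^1)=k[\eta]/\eta^2$. The monodromy of a line bundle on a loop space is its Chern character [TV], so $m_\lambda=1\pm\langle\alpha_i,\lambda\rangle\eta$. Multiplication by $\eta$ is nonzero on the structure sheaf, and $H_1A^s_{a_i}$ is one-dimensional. Hence $\partial_\lambda y$ is $\langle\alpha_i,\lambda\rangle$ times a fixed nonzero class. ∎

**Lemma 4.3.2.** *Let $|\beta|\ge2$. Suppose $f:\mathcal C\to\mathcal C^s$ is an isomorphism on $A_\gamma$ for all $\gamma<\beta$. Then $H_*A_\beta(\mathcal C)\to H_*A^s_\beta$ is surjective.*

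*Proof.* By Lemma 4.1.3(a), it suffices to show that $A^s_\beta\to K_\beta(\mathcal C^s)[-1]$ is zero on homology. Up to shift, this is the inclusion of $\mathfrak A_\beta$ into the bar construction of $\mathfrak A$.

The algebra $\mathfrak A$ is free graded commutative on $\check{\mathfrak n}^*[-1]\oplus V[-2]$, with quadratic differential. Grade its bar construction by word length minus bar length. Both differentials raise this grading by one. Symmetric algebras are Koszul, so the homology lies in grading zero.

It follows that classes of word length at least $2$ map to zero. The cocycles of word length $1$ form $H^1(\check{\mathfrak n})\oplus V^{\check{\mathfrak n}}$, which vanishes in weight $-\beta$. ∎

### 4.4. Proof of Theorem 1.3.5

We construct a sequence $\underline\Lambda=\mathcal C_0\to\mathcal C_1\to\cdots$ in $\mathsf{Pos}^\sigma$, with compatible maps $\mathcal C^a\leftarrow\mathcal C_h\to\mathcal C^s$, such that:

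- both maps are isomorphisms on $A_\beta$ for $|\beta|\le h$;
- $Q_\beta(\mathcal C_h)=0$ for $|\beta|>h$.

The colimit is then equivalent to both $\mathcal C^a$ and $\mathcal C^s$, which proves the theorem.

For $h=1$, take $\mathcal C_1=\mathsf{Free}(\bigoplus_iA^a_{a_i})$ and use Lemmas 4.1.3 and 4.3.1.

Now let $h\ge2$, and suppose $\mathcal C_{h-1}$ is given. Fix $\beta$ of height $h$. Put $L=A_\beta(\mathcal C_{h-1})$, and let $F_\beta$ be the fiber of $L\to A^a_\beta$. By Lemma 4.1.3(a), $F_\beta\simeq Q_\beta(\mathcal C^a)[-1]$.

**4.4.1. Degrees.** By §2.4.1 and Proposition 2.4.2, the complexes $A^a_\beta$ and $A^s_\beta$ have the same Betti numbers, and their homology lies in degrees $\le2h-2$. By Proposition 4.2.1, the homology of $F_\beta$ then lies in degrees $\ge2h-2$. Moreover,
$$H_{2h-2}F_\beta\simeq(H_{2h-2}A^a_\beta)^*,$$
by an isomorphism which anticommutes with $\sigma$.

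**4.4.2. Signs.** Let $i\le2h-3$. Then $H_iL\to H_iA^a_\beta$ is an isomorphism. The map $H_iL\to H_iA^s_\beta$ is surjective by Lemma 4.3.2, and hence bijective by dimension. So $\sigma$ has the same trace on $H_iA^a_\beta$ and $H_iA^s_\beta$. By (4.1.5), the traces also agree in the remaining degree $2h-2$.

By §2.4.1 and §4.1.4, $\sigma$ acts on $H_{2h-2}A^s_\beta$ as the scalar $(-1)^h$. On $H_{2h-2}A^a_\beta$, it is an involution with the same trace on a space of the same dimension, so it is the same scalar. Therefore $\sigma$ acts on $H_{2h-2}F_\beta$ as $-(-1)^h$.

**4.4.3. Attaching the cells.** The algebra $R$ is connective with $H_0R=k$. By §4.4.1, the space of $R$-linear maps $F_\beta\to A^s_\beta$ is therefore discrete, and it equals
$$\operatorname{Hom}(H_{2h-2}F_\beta,\,H_{2h-2}A^s_\beta).$$
By §4.4.2, $\sigma$ acts on it by $-1$. Hence the composite $F_\beta\to L\to A^s_\beta$ is equivariantly null-homotopic.

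Define $\mathcal C_h$ as the pushout of
$$\underline\Lambda\leftarrow\mathsf{Free}\Big(\bigoplus_{|\beta|=h}F_\beta\Big)\to\mathcal C_{h-1}.$$
The tautological null-homotopies extend the map to $\mathcal C^a$. The null-homotopies just found extend the map to $\mathcal C^s$.

By Lemma 4.1.3(b), $Q$ changes only in height $h$, where it becomes $F_\beta[1]\simeq Q_\beta(\mathcal C^a)$. By Lemma 4.1.3(a), $A$ is unchanged in lower heights, and $\mathcal C_h\to\mathcal C^a$ is an isomorphism in heights $\le h$. In height $h$, the map to $\mathcal C^s$ is surjective on homology by Lemma 4.3.2. It is then an isomorphism by Proposition 2.4.2. This completes the induction. ∎

### 4.5. Proof of Theorem 1.3.6

Twisting by the sign is a symmetric monoidal endofunctor of $\mathbb Z/2$-graded DG categories whose underlying functor is the identity. So it commutes with factorization homology, and it does not change the resulting DG category. Theorems 1.3.2 and 1.3.5, together with (1.1.1), now give
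$$\mathsf{Eis}^{\mathsf{auto}}_{G,B}\simeq\int_M\mathsf H^{\mathsf{auto}}_{G,B}\simeq\int_M\mathsf H^\epsilon_{\check G,\check B}\simeq\mathsf{IndCoh}_{\mathsf{LS}_{\check B}(M)}\big(\mathsf{LS}_{\check G,\check B}(M,\partial M)\big).$$

The equivalence $\mathcal C^a\simeq\mathcal C^s$ is compatible with the $\mathsf E_2$-functors from $\underline\Lambda$, which we can also integrate over $M$. On the automorphic side we obtain $p_!q^*$, up to a shift in each degree, by Lemma 3.1.3 and Remark 3.4.1. On the spectral side we obtain the integral of $\mathsf{Rep}(\check T)\to\mathsf{Rep}(\check B)\to\mathsf H_{\check G,\check B}$. This is pullback from $\mathsf{LS}_{\check T}(M)$ to $\mathsf{LS}_{\check B}(M)$ followed by pushforward, which is the spectral Eisenstein functor. The shifts and signs are absorbed into the equivalence $\mathsf{Loc}(\mathsf{Bun}_{T,1})\simeq\mathsf{QCoh}(\mathsf{LS}_{\check T}(M))$. ∎
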